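\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,float,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\so}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\vec{1}}
\newcommand{\sm}{\setminus}
\newcommand{\wF}{\widetilde{F}}
\newcommand{\sieve}{\textup{\textsf{Sieve}}}
\newcommand{\block}{\textup{\textsf{BlockMin}}}

\title{An Optimal Quantum Speed-up for\\ Approximate Submodular Function Minimization}
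\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In approximate submodular minimization, one is given an evaluation oracle to a submodular function with range $[-1,1]$ on a ground set of size $n$, and must find a set whose value is within $\eps$ of the minimum. The classical algorithm of~\cite{ALS20} does so with $\so(n/\eps^2)$ queries. This is fewer than the quantum algorithm of~\cite{HRRS19}, whose authors left open whether the problem has any quantum speed-up.

We give a quantum algorithm that makes $\sqrt n\cdot\poly(\log n,1/\eps)$ queries. For every constant $\eps<1/2$, we show that $\Omega(\sqrt n)$ quantum queries and $\Omega(n)$ classical queries are necessary. Thus the speed-up in $n$ is exactly quadratic, up to logarithmic factors. We also show that exact minimization requires $\Omega(n)$ quantum queries, which answers a second question of~\cite{HRRS19}. The algorithm rests on a filter based on the quantum Zeno effect, which extends the quadratic speed-up for group testing from the OR function to all monotone submodular functions.
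\end{abstract}

%=====================================================================
\section{Introduction}

\subsection{Submodular Minimization}

A function $F$ on the subsets of an $n$-element set $V$ is submodular if the marginal value $F(X\cup\{i\})-F(X)$ of an element $i\notin X$ can only decrease when $X$ grows. Cut functions, coverage functions, matroid ranks and entropies are all of this kind. Such a function can be minimized with polynomially many evaluations~\cite{GLS81}, and the number of evaluations needed is a basic question of combinatorial optimization. For exact minimization, $\so(n^2)$ classical queries suffice~\cite{LSW15,Jia21,EN26}, while deterministic algorithms need $\Omega(n\log n)$ queries~\cite{CGJS22}, improving on the bound of $n$ in~\cite{Har08}.

This paper is mainly about the approximate problem, where $F$ has range $[-1,1]$ and we want a set $\bar S$ with $F(\bar S)\le\min_S F(S)+\eps$. It includes the exact minimization of integer-valued functions bounded by $M$, by rescaling and taking $\eps<1/M$.

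\subsection{Quantum Algorithms for Optimization}

A quantum algorithm may evaluate the objective on a superposition of inputs. For convex minimization in dimension $n$, this reduces the number of queries from $\so(n^2)$ to $\so(n)$~\cite{vAGGW20,CCLW20}, because a subgradient can be obtained from very few function values~\cite{Jor05}. At high accuracy the bound $\so(n)$ is now known to be optimal~\cite{Chi26,ACF26}. These algorithms do not directly help with submodular minimization, since a single value of the convex relaxation (the Lov\'asz extension) involves $n$ values of $F$. For submodular \emph{maximization}, Jiang et al.~\cite{JSY26} recently obtained quadratic and even exponential savings in queries.

\subsection{Previous Work}

\paragraph{Subgradient descent in \cite{HK12,CLSW17,HRRS19,ALS20}.}
These algorithms perform about $n/\eps^2$ steps of subgradient descent on the Lov\'asz extension. Exact subgradients lead to $O(n^2/\eps^2)$ queries~\cite{HK12}. Sparse estimates reduce this to $\so(n^{5/3}/\eps^2)$~\cite{CLSW17}, then to $\so(n^{3/2}/\eps^2)$~\cite{HRRS19}, and finally to $\so(n/\eps^2)$~\cite{ALS20}. Hamoudi, Rebentrost, Rosmanis and Santha~\cite{HRRS19} also used quantum sampling to reach $\so(n^{5/4}/\eps^{5/2})$ queries. They raised the problem of a quantum speed-up over the best classical algorithms, and asked whether the $\Omega(n)$ lower bound for exact minimization holds for quantum algorithms. As long as each step moves only a few coordinates, this approach cannot go below $n$ queries.

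\paragraph{Estimating all marginal values at once in \cite{JSY26}.}
As in the Bernstein--Vazirani algorithm~\cite{BV97}, one phase query to a product state carries information about the marginal values of all the elements. This observation drives the algorithms of~\cite{JSY26}, and we use a variant of it (Lemma~\ref{Lem:test}). It is not enough for minimization. If $F(X)$ contains a term that equals $1$ whenever $X$ meets a hidden set $R$ of size $n/2$, then this term is constant on almost all sets, although a good solution has to avoid $R$ entirely.

\paragraph{Group testing in \cite{AM14,Bel15,MS22}.}
Learning $R$ from this term is the group testing problem. Belovs~\cite{Bel15} solved it with $O(\sqrt n)$ quantum queries through the adversary bound, matching a lower bound of Ambainis and Montanaro~\cite{AM14}. A time-efficient version is given in~\cite{MS22}. These algorithms use that the elements outside $R$ have no effect at all on the oracle. In a general submodular function, the marginal values have all orders of magnitude and depend on the other elements present.

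\subsection{Our Contributions}

We determine how the quantum query complexity of approximate submodular minimization depends on $n$. All results refer to the standard evaluation oracle, which accepts any superposition of sets.

\medskip
\noindent\textbf{Statement of Theorem \ref{Thm:main}.} \emph{Given a submodular function $F:2^V\to[-1,1]$ and $0<\eps<1$, a quantum algorithm can find, with probability at least $2/3$, a set $\bar S$ with $F(\bar S)\le\min_S F(S)+\eps$ using $\sqrt n\cdot\poly(\log n,1/\eps)$ queries.}
\medskip

In particular, integer-valued functions bounded by $M$ can be minimized exactly with $\sqrt n\cdot\poly(\log n,M)$ queries. The algorithm runs in polynomial time. The degree of the polynomial in $1/\eps$ is large and we have not optimized it, so the bound improves on~\cite{ALS20} only when $1/\eps$ is at most a small power of $n$.

\paragraph{Quantum filtering.}
Let $h$ be monotone and submodular. We want to collect the elements $i$ with $h(\{i\})\le\theta$ into a set of value $\so(\theta n)$. We take one qubit per element and slowly rotate all of them from $\ket0$ to $\ket1$. About $\sqrt n$ times along the way, we test for elements of large marginal value and reset their qubits. The elements of small value barely feel the tests, whereas the others are held back by the Zeno effect~\cite{MS77}, much as in interaction-free measurement~\cite{KWH95,LL16}. The difficulty is that several costly elements can enter together and mask one another. We control this with a potential function that allows a few deletions, with geometrically increasing weights (Theorem~\ref{Thm:filter}).

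\paragraph{From filtering to minimization.}
Two further ideas are needed. First, we use the filter to compute approximate subgradients of a monotone function whose mass is spread over the coordinates (Proposition~\ref{Prop:flat}). With these, subgradient descent needs a number of steps that does not depend on $n$. Second, we reduce the general case to the monotone one. We keep two nested sets $B\subseteq X$, and evaluate $F$ on $B$ together with a random half of $X$. As a function of $X$ this is monotone up to a small linear term, and a symmetric statement holds for $B$. A local search that changes only one side at a time then reaches a global near-minimum (Theorem~\ref{Thm:frame}).

\paragraph{Lower bounds.}
The following bounds apply the adversary method to search with wildcards~\cite{AM14} and to the layered functions of~\cite{CGJS22}.

\medskip
\noindent\textbf{Statement of Theorems \ref{Thm:lbApprox} and \ref{Thm:lbExact}.} \emph{For every constant $\eps<1/2$, approximate submodular minimization requires $\Omega(\sqrt n)$ quantum queries and $\Omega(n)$ randomized queries. Exact submodular minimization requires $\Omega(n)$ quantum queries.}

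\subsection{Organization of the Paper}

Section~\ref{Sec:filter} contains the quantum subroutines. Section~\ref{Sec:frame} is classical and independent of it. It reduces approximate minimization to one procedure, specified in Assumption~\ref{Assp:block}. That procedure is constructed in Section~\ref{Sec:algo}. The lower bounds are in Section~\ref{Sec:lower}.

\subsection{Open Questions}

We do not know the optimal dependence on $\eps$. For exact minimization, the gap between $\Omega(n)$ and $\so(n^2)$ quantum queries is not closed here. Our lower bound uses values with $\Theta(n\log n)$ bits, so it is also natural to ask whether $o(n)$ queries suffice for all integer-valued functions bounded by a polynomial in $n$.

%=====================================================================
\section{Preliminaries}
\label{Sec:prelim}

\paragraph{Notations.}
Let $V=[n]$. We write $X+i=X\cup\{i\}$, $X-i=X\sm\{i\}$ and $X_{<i}=\{j\in X:j<i\}$. For a set function $F$, an element $i$ and a set $Z$, we let
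\[F(i\mid X)=F(X+i)-F(X-i),\qquad F(Z\mid X)=F(X\cup Z)-F(X).\]
Note that $F(i\mid X)$ does not depend on whether $i\in X$. For a vector $v$ we let $v(X)=\sum_{i\in X}v_i$, and we write $v=v^+-v^-$ for its decomposition into non-negative positive and negative parts. The indicator vector of $X$ is $\one_X$. If $P$ is a set and $0<q<1$, then $P_q$ is a random subset containing each element of $P$ independently with probability $q$. A \emph{polymatroid function} is a monotone submodular function $h$ with $h(\varnothing)=0$ and range in $[0,1]$.

\paragraph{Lov\'asz extension.}
Suppose that $F(\varnothing)=0$. For $x\in\R^n$, choose an ordering with $x_{\pi_1}\ge\dots\ge x_{\pi_n}$ and let $f(x)=\sum_j F(\pi_j\mid\{\pi_1,\dots,\pi_{j-1}\})\,x_{\pi_j}$. We use the following standard facts~\cite{Lov83,Mur03,Bac13,CLSW17}.

\begin{fact}
\label{Fact:basic}
Let $F$ be submodular, and let $A$ and $X$ be disjoint.
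\begin{enumerate}
\item $\sum_{i\in X}F(i\mid A\cup X)\le F(X\mid A)\le\sum_{i\in X}F(i\mid A)$.
\item For $Y\subseteq X$ we have $\sum_{i\in Y}F(i\mid A\cup X_{<i})\le F(Y\mid A)$, with equality if $Y=X$.
\item The Lov\'asz extension $f$ is convex. It satisfies $f(x\vee y)+f(x\wedge y)\le f(x)+f(y)$ and $f(x+t\one_V)=f(x)+tF(V)$. If $x\in\{0,\dots,K\}^n$ then $f(x)=\sum_{\ell=1}^K F(\{i:x_i\ge\ell\})$. If $F$ has range $[-1,1]$ then $|f(x)-f(y)|\le3\|x-y\|_\infty$.
\end{enumerate}
\end{fact}

\paragraph{Random subsets.}
The first lemma is a form of the usual sprinkling argument~\cite{BT87}. The second says that rare deletions cannot take much value away from a random set, even when they depend on that set.

\begin{lemma}
\label{Lem:tail}
Let $\varphi\ge0$ be a non-increasing set function, and let $\mathcal E$ be an event of probability at most $\kappa$, arbitrarily correlated with $P_q$. Then $\E[\varphi(P_q)1_{\mathcal E}]\le\sqrt\kappa\;\E\varphi(P_{q/2})$.
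\end{lemma}

\begin{proof}
The set $P_q$ can be coupled to contain two independent copies of $P_{q/2}$. Hence $\Pr[\varphi(P_q)>t]\le\Pr[\varphi(P_{q/2})>t]^2$. Since $\min(a,b)\le\sqrt{ab}$, we get $\Pr[\varphi(P_q)>t\text{ and }\mathcal E]\le\sqrt\kappa\,\Pr[\varphi(P_{q/2})>t]$. Integrate over $t\ge0$.
\end{proof}

\begin{lemma}
\label{Lem:delete}
Let $F$ be submodular and $G=P_q$. Let $R$ be a random set with $\Pr[i\in R\mid i\in G]\le\kappa$ for all $i\in P$. Then
\[\E[F(G)-F(G\sm R)]\le2\sqrt\kappa\;\E\Bigl[\max_{Y\subseteq P_{q/2}}F(Y)-F(\varnothing)\Bigr].\]
\end{lemma}

\begin{proof}
By Fact~\ref{Fact:basic}(2), $F(G)-F(G\sm R)\le\sum_{i\in G\cap R}F(i\mid G_{<i})^+$. Let $G'=P_{q/2}$, and apply Lemma~\ref{Lem:tail} to each term conditioned on $i\in G$. The expected sum is at most
\[q\sqrt\kappa\sum_{i\in P}\E F(i\mid G'_{<i})^+=2\sqrt\kappa\;\E\sum_{i\in G'}F(i\mid G'_{<i})^+ .\]
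Now apply Fact~\ref{Fact:basic}(2) to the set $Y\subseteq G'$ of indices with a positive term.
\end{proof}

\paragraph{Models of Computation.}
A classical query returns $F(X)$ for a set $X$. A quantum query is the unitary $\ket X\ket b\mapsto\ket X\ket{b\oplus F(X)}$, where the values have an exact finite encoding. Two queries implement $\ket X\mapsto e^{\ii\lambda F(X)}\ket X$ for any real $\lambda$. This is the model of~\cite{JSY26}. The algorithm of~\cite{HRRS19} only queries superpositions of the prefixes of a classically stored permutation. We show in Section~\ref{Sec:lower} that $\Omega(n/\log n)$ queries are needed under that restriction.

A subroutine succeeds \emph{with high probability} if its failure probability can be made any $\beta>0$ at the price of a factor $\poly(\log(1/\beta))$ in its cost. We take $1/\beta$ to be a sufficiently large polynomial in $n/\eps$. In the analysis, we replace the output of a failed call by a correct one. By a union bound, this changes the law of the whole execution by an arbitrarily small amount. Query counts are in expectation until Theorem~\ref{Thm:main}.

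%=====================================================================
\section{Quantum Filtering for Polymatroid Functions}
\label{Sec:filter}

\subsection{The Marginal Test}

Let $F$ be a set function on $U$, and consider a register with basis states $\ket X$ for $X\subseteq U$. The \emph{marginal test} with parameters $0<q<1$ and $\tau>0$ is the following variant of the phase experiment of~\cite{JSY26}. Prepare one ancilla per element in the state $\ket\alpha=\sqrt{1-q}\ket0+\sqrt q\ket1$, so that the ancillas hold a superposition of sets $B\subseteq U$. Draw $\lambda$ from the centered Cauchy distribution of scale $1/\tau$, and apply
\[\ket X\ket B\mapsto e^{\ii\lambda F(X\cap B)}\ket X\ket B.\]
Measure each ancilla in the basis $\{\ket\alpha,\ket{\alpha^\perp}\}$, and \emph{flag} the elements with outcome $\ket{\alpha^\perp}$. The test uses two queries, and its Kraus operators are diagonal in the basis $\ket X$.

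\begin{lemma}
\label{Lem:test}
On input $\ket X$, no element outside $X$ is flagged, and each $i\in X$ is flagged with probability $2q(1-q)\,\E\bigl[1-e^{-|F(i\mid X_q)|/\tau}\bigr]$.
\end{lemma}

\begin{proof}
If $i\notin X$ then the phase does not involve the ancilla of $i$. If $i\in X$, trace out the other ancillas. What remains is the mixture of the states $\sqrt{1-q}\ket0+\sqrt q\,e^{\ii\lambda\Delta}\ket1$ with $\Delta=F(i\mid X_q)$. Such a state is flagged with probability $2q(1-q)(1-\cos\lambda\Delta)$, and $\E_\lambda\cos\lambda\Delta=e^{-|\Delta|/\tau}$.
\end{proof}

\subsection{The Zeno Filter}

Let $h$ be a polymatroid function on a set $U$ of size $m\ge1$, and let $0<\theta\le2$. With $c_0$ a sufficiently large constant, we set
\[s=\lceil10\log_2(4m/\theta)\rceil,\qquad\Lambda=c_0s^4,\qquad\tau=\Lambda\theta\sqrt m/8,\qquad\nu=(2s+3)\sqrt m.\]
These parameters satisfy $2^{-s}\le\theta\le\tau$ and $\nu me^{-s}\le\theta\sqrt m$. A \emph{cleaning} of the register consists of $8s^2$ marginal tests for $h$ with parameters $q=1/(2s)$ and $\tau$, after which the qubit of every element flagged at least once is reset to $\ket0$.

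\begin{algorithm}[H]
\caption{Zeno filter.}
\label{Algo:filter}
\textbf{Input:} a polymatroid function $h$ on $U$, a real $0<\theta\le2$.\\
\textbf{Output:} a set $X\subseteq U$.
\begin{algorithmic}[1]
\State Prepare $\ket\varnothing$, and sample a Poisson process of rate $\nu$ on the time interval $[0,\pi/2]$.
\State Evolve for time $\pi/2$ under $D=\sum_{i\in U}\sigma_y^{(i)}$, pausing for a cleaning at each point of the process.
\State Perform one more cleaning, measure the register, and output the result.
\end{algorithmic}
\end{algorithm}

The evolution under $D$ rotates each qubit separately and makes no query. To analyze the algorithm, we define for $0\le j\le s$
\[\phi_j(X)=\min_{Z\subseteq X,\ |Z|\le j}\bigl(h(X\sm Z)+\tau|Z|\bigr),\qquad\Phi=\sum_{j=0}^s w_j\phi_j,\qquad w_j=\frac{2^j}{2^{s+1}-1}.\]
These functions are monotone, and $0\le\Phi\le h$. Given $X$, we also define
\[d_i=\max_{|Z|\le s}h(i\mid X\sm Z)\quad(i\in X),\qquad H=\{i\in X:d_i\ge\tau\},\qquad\xi=\Phi(X)-h(X\sm H).\]
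A cleaning will remove $H$, and so lower $\Phi$ by about $\xi$. The next lemma shows that $\xi$ also controls all the large marginal values of $\Phi$.

\begin{lemma}
\label{Lem:potential}
For every $X\subseteq U$, we have $\xi\ge0$ and
\begin{enumerate}
\item $\Phi(i\mid X)\le2\tau+2\xi$ for all $i\notin X$,
\item $\Phi(i\mid X)\le\min\{d_i,\,h(i\mid X\sm H)\}$ for all $i\in X\sm H$,
\item $\sum_{i\in H}\Phi(i\mid X)\le(2s+1)\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_j=\phi_j(X)-h(X\sm H)$, so that $\xi=\sum_jw_j\xi_j$. Fix $j$. Let $Z^*$ attain $\phi_j(X)$ and, for $i\in X$, let $Z^i$ attain $\phi_j(X-i)$. By optimality, every $z\in Z^*$ satisfies $h(z\mid X\sm Z^*)\ge\tau$. Likewise, every $z\in Z^i$ satisfies $h(z\mid X\sm(Z^i-z+i))\ge\tau$. Thus $Z^*$ and all the $Z^i$ are subsets of $H$. In particular $\xi_j\ge0$.

(1) Let $i\notin X$. If $j\ge1$, then $\phi_j(X+i)\le\phi_{j-1}(X)+\tau$, and so $\phi_j(i\mid X)\le\tau+\xi_{j-1}$. Also $\phi_0(i\mid X)\le1$. The claim follows from $w_j=2w_{j-1}$ and $w_0\le2^{-s}\le\tau$.

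(2) For any $i\in X$, using $Z^i$ as a candidate for $\phi_j(X)$ gives
\begin{equation}
\label{Eq:down}
\phi_j(i\mid X)\le h(i\mid X\sm Z^i).
\end{equation}
The right-hand side is at most $d_i$. It is also at most $h(i\mid X\sm H)$, because $Z^i\subseteq H$.

(3) For $i\in H$ we have $\phi_j(X-i)\ge h(X\sm H)$, hence $\phi_j(i\mid X)\le\xi_j$. So the elements of $Z^*$ contribute at most $s\xi_j$. Next, add the elements of $H\sm Z^*$ to $X\sm H$ in a uniformly random order. The increments of $h$ are non-negative and sum to $h(X\sm Z^*)-h(X\sm H)\le\xi_j$. With probability at least $1/(s+1)$, the element $i$ is added while all of $Z^i$ is absent. In that case its increment is at least $\phi_j(i\mid X)$, by~\eqref{Eq:down}. So the elements of $H\sm Z^*$ contribute at most $(s+1)\xi_j$. Averaging over $j$ finishes the proof.
\end{proof}

\begin{theorem}
\label{Thm:filter}
Algorithm~\ref{Algo:filter} makes $O(s^3\sqrt m)$ queries. Its output satisfies $\Pr[i\in X]\ge0.99$ for every $i$ with $h(\{i\})\le\theta$, and $\E h(X)\le\Lambda\theta m$.
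\end{theorem}

\begin{proof}
The expected number of tests is $8s^2(\nu\pi/2+1)=O(s^3\sqrt m)$.

\emph{Elements of small value are kept.} Suppose that $h(\{i\})\le\theta$, and run the algorithm with $h'(X)=h(X-i)$ in place of $h$. The tests then neither act on qubit $i$ nor flag it, so it ends in the state $e^{-\ii\sigma_y\pi/2}\ket0=\ket1$. Since $|h-h'|\le\theta$, the phase operators of a test in the two runs differ in norm by at most $\min(2,|\lambda|\theta)$. Let $x=\theta/\tau=8/(\Lambda\sqrt m)$. As $\Pr[|\lambda|\theta>t]\le x/t$, this norm has expectation at most $x(1+\ln(2/x))$. Summing over the tests, the two output distributions are at distance $O(s^3\log(\Lambda m)/\Lambda)$. This is at most $0.01$ when $c_0$ is large enough.

\emph{Effect of a cleaning.} A cleaning acts on the diagonal of the density matrix as a Markov chain $X\mapsto X\sm R$, where $R$ is the set of flagged elements. A fixed set of at most $s$ elements avoids $X_q$ with probability at least $1/2$. By Lemma~\ref{Lem:test}, a single test therefore flags $i\in X$ with probability at least $\min(1,d_i/\tau)/(8s)$. The tests are independent given $X$. So $H\subseteq R$ except with probability $me^{-s}$, and each $i\in X\sm H$ lies in $R$ with probability at least $d_i/(2\tau)$. By Fact~\ref{Fact:basic}(1) and Lemma~\ref{Lem:potential}(2),
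\begin{align}
\E\Phi(X\sm R)\le\E h(X\sm R)&\le h(X\sm H)-\sum_{i\in X\sm H}\frac{d_i}{2\tau}\,h(i\mid X\sm H)+me^{-s}\notag\\
&\le\Phi(X)-\xi-\frac\zeta2+me^{-s},\qquad\text{where }\zeta=\frac1\tau\sum_{i\in X\sm H}\Phi(i\mid X)^2.\label{Eq:clean}
\end{align}

\emph{Effect of the rotation.} Let $\rho$ be the state at time $t$, averaged over all the randomness and measurement outcomes. It satisfies $\dot\rho=-\ii[D,\rho]+\nu(\mathcal C(\rho)-\rho)$, where $\mathcal C$ is the cleaning channel. View $\Phi$ as a diagonal operator. The contribution of the first term to $\frac{d}{dt}\mathrm{tr}(\Phi\rho)$ is a sum over the edges $\{X-i,X\}$ of the hypercube. An edge with $\Delta=\Phi(i\mid X)>0$ contributes at most
\[2\Delta|\rho_{X,X-i}|\le\Delta\kappa\,\rho_{X,X}+\frac\Delta\kappa\,\rho_{X-i,X-i}\]
for any $\kappa>0$, because $\rho$ is positive semidefinite. We choose $\kappa=\sqrt m\min(1,\Delta/\tau)$, so that $\Delta/\kappa\le(\tau+\Delta)/\sqrt m$. We now collect the coefficient of each $\rho_{X,X}$, using Lemma~\ref{Lem:potential}. The edges going up from $X$ give at most $\sqrt m\,(3\tau+2\xi)$. The edges going down from $X$ give at most $\sqrt m\,((2s+1)\xi+\zeta)$.

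Adding the effect~\eqref{Eq:clean} of the cleanings, the total coefficient of $\rho_{X,X}$ is at most
\[\sqrt m\,\bigl(3\tau+(2s+3)\xi+\zeta\bigr)-\nu\Bigl(\xi+\frac\zeta2-me^{-s}\Bigr)\le4\tau\sqrt m=\frac{\Lambda\theta m}2.\]
Since $\Phi(\varnothing)=0$, we get $\mathrm{tr}(\Phi\rho)\le\pi\Lambda\theta m/4$ at time $\pi/2$. By~\eqref{Eq:clean}, after the last cleaning we have $\E h(X)\le\pi\Lambda\theta m/4+me^{-s}\le\Lambda\theta m$.
\end{proof}

\subsection{Removing the Logarithmic Loss}

Subgradient descent cannot tolerate the factor $\Lambda$ in Theorem~\ref{Thm:filter}. We remove it by filtering random subsets, and then estimating the marginal values of the elements that survive.

\begin{proposition}
\label{Prop:sieve}
Let $h$ be a polymatroid function on a set $U$ of size $m$, and let $0<\theta\le2$ and $0<\gamma\le1$. There is a procedure $\sieve(h,U,\theta,\gamma)$ that makes $\sqrt m\cdot\poly(\log(4m/\theta),1/\gamma)$ queries, and outputs with high probability a set $Q\subseteq U$ such that
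\begin{enumerate}
\item $Q$ contains every $i\in U$ with $h(\{i\})\le\theta$,
\item $h(X)\le\theta|X|+\gamma\theta m$ for every $X\subseteq Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $m\ge1$. Let $q=\gamma/(8\Lambda)$. Consider running Algorithm~\ref{Algo:filter} on the random ground set $U_q$, and let $\pi_i$ be the probability that $i$ is in the output given that $i\in U_q$. From $\so(1/q)$ independent runs we obtain, with high probability, a set $P$ such that
\[\{i:\pi_i\ge0.99\}\subseteq P\subseteq\{i:\pi_i\ge15/16\}.\]
Fix this set, and let $Y$ be the output of a fresh run. Apply Lemma~\ref{Lem:delete} with $G=P\cap U_q$, $R=P\sm Y$ and $\kappa=1/16$. It gives $\E h(P_q)-\E h(Y)\le\frac12\E h(P_q)$. By Theorem~\ref{Thm:filter},
\begin{equation}
\label{Eq:flatP}
\E h(P_q)\le2\Lambda\theta qm=\gamma\theta m/4.
\end{equation}

Let $\Delta_i=h(i\mid P_q)$, $\tau'=2^{13}\Lambda^2\theta/\gamma^3$ and $e_i=\tau'\,\E[1-e^{-\Delta_i/\tau'}]$. By Lemma~\ref{Lem:test}, $\poly(\Lambda/\gamma)$ marginal tests on $\ket P$ estimate all the $e_i$ within $\gamma\theta/16$. We output the set $Q$ of elements of $P$ whose estimate is at most $(1+\gamma/16)\theta$. Property 1 follows from Theorem~\ref{Thm:filter} and $e_i\le h(\{i\})$.

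For property 2, note that $e_i\le(1+\gamma/8)\theta$ for all $i\in Q$. Let $\mathcal E_i$ be the event $\Delta_i>\gamma\tau'/8$. The inequality $x\le(1+x)(1-e^{-x})$ gives $\E[\Delta_i(1-1_{\mathcal E_i})]\le(1+\gamma/8)e_i\le(1+\gamma/2)\theta$. Markov's inequality gives $\Pr[\mathcal E_i]\le32\theta/(\gamma\tau')=(q/2)^2$. So, by Lemma~\ref{Lem:tail} and Fact~\ref{Fact:basic}(1),
\[\sum_{i\in Q}\E[\Delta_i1_{\mathcal E_i}]\le\frac q2\sum_{i\in P}\E h(i\mid P_{q/2})\le\E h(P_{q/2})\le\E h(P_q).\]
For $X\subseteq Q$ we conclude that
\[h(X)\le\E h(P_q)+\sum_{i\in X}\E\Delta_i\le2\,\E h(P_q)+(1+\gamma/2)\theta|X|,\]
which is at most $\theta|X|+\gamma\theta m$ by~\eqref{Eq:flatP}.
\end{proof}

%=====================================================================
\section{Framework for Approximate Submodular Minimization}
\label{Sec:frame}

From now on $G=V_{1/2}$ is a uniformly random subset of $V$. For two sets $B$ and $X$, let
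\[\wF(B,X)=\E\,F\bigl((X\cap G)\cup(B\sm G)\bigr).\]
If $B\subseteq X$, this equals $\E F(B\cup(X\cap G))$. We show in this section that $F$ can be minimized by optimizing only one argument of $\wF$ at a time. The procedure that we need is the following.

\begin{assumption}[Block Minimization]
\label{Assp:block}
The procedure $\block$ takes a submodular function $F:2^V\to[-1,1]$, sets $B_1,\dots,B_k\subseteq C\subseteq C'$, a vector $v$ with $\|v\|_1\le k$, and a real $0<\eta<1$. With high probability, it minimizes
\[\frac1k\sum_{s=1}^k\wF(B_s,X)+v(X)\qquad\text{over }C\subseteq X\subseteq C'\]
up to additive error $\eta$.
\end{assumption}

The same procedure handles the first argument. Indeed, $F^c(X)=F(V\sm X)$ is submodular, and $\wF(B,X)=\widetilde{F^c}(V\sm X,V\sm B)$. So we can also minimize $\frac1k\sum_s\wF(B,X_s)+v(B)$ over $C\subseteq B\subseteq C'$, provided that $C'\subseteq X_s$ for all $s$.

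By shifting $F$ and halving both $F$ and $\eps$, we may assume that $F(\varnothing)=0$. Let $L=\lceil c_1\ln(2n/\eps)/\eps\rceil$ for a sufficiently large constant $c_1$, and set $k=L^2$ and $K=L^3$. Each element $i$ has an upper position $x_i$ and a lower position $y_i$. For $s\in\mathbb Z$, let $z^{G,s}$ be the vector with entries $x_i$ for $i\in G$ and $y_i-s$ for $i\notin G$. We define
\[\Psi(x,y)=\frac1k\sum_{s=1}^k\E f(z^{G,s})+\Pi(x,y),\qquad\Pi(x,y)=\sum_{i\in V}4K\,e^{(y_i-x_i)/k}.\]
The penalty $\Pi$ keeps $y$ below $x$, and the random shift $s$ weakens the interaction between $x$ and $y$. We minimize $\Psi$ over the box $\mathcal B=\{0,\dots,K\}^n\times\{k,\dots,K\}^n$. With the level sets $X_\ell=\{i:x_i\ge\ell\}$ and $Y_\ell=\{i:y_i\ge\ell\}$, we have on $\mathcal B$
\begin{equation}
\label{Eq:levels}
\Psi(x,y)=\sum_{\ell=1}^K\frac1k\sum_{s=1}^k\wF(Y_{\ell+s},X_\ell)+\Pi(x,y).
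\end{equation}

Let $d=\lceil k\ln(4Kn)\rceil$. For $S\subseteq V$, let $p^S\in\mathcal B$ be the point with $(x_i,y_i)=(K,K-d)$ for $i\in S$, and $(x_i,y_i)=(k+d,k)$ for $i\notin S$. At this point $\Pi\le1$, and all but $2(k+d)$ of the $K$ level sets of $z^{G,s}$ are equal to $S$. Thus, for $c_1$ large enough,
\begin{equation}
\label{Eq:comparator}
\Psi(p^S)\le KF(S)+4(k+d)+1\le K\bigl(F(S)+\eps/4\bigr).
\end{equation}

A \emph{move} goes from $(x,y)$ to a point of $\mathcal B$ of one of the four types $(x\pm\one_Z,y)$ and $(x,y\pm\one_Z)$, where $Z\subseteq V$.

\begin{algorithm}[H]
\caption{Local search for $\Psi$.}
\label{Algo:search}
\textbf{Input:} a submodular function $F:2^V\to[-1,1]$ with $F(\varnothing)=0$, a real $0<\eps<1$.\\
\textbf{Output:} a set $\bar S\subseteq V$.
\begin{algorithmic}[1]
\State Set $(x,y)=p^\varnothing$.
\State For each of the four types, use $\block$ to find a move that minimizes $\Psi$ up to $\eps/64$.
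\State Estimate the decrease of $\Psi$ under each of these moves within $\eps/64$, by classical sampling.
\State If some estimate is at least $\eps/32$, perform that move and return to line 2.
\State Sample $20$ independent sets $\{i:z_i^{G,s}\ge\ell\}$, with $G$, $s\in[k]$ and $\ell\in[K]$ uniform. Output the one of smallest value.
\end{algorithmic}
\end{algorithm}

The first half of the next proof is the usual steepest descent argument of discrete convex analysis~\cite{Mur03}.

\begin{lemma}
\label{Lem:move}
Let $p,p^*\in\mathcal B$ satisfy $\Psi(p)\ge\Psi(p^*)+\eps K/2$. Then some move from $p$ decreases $\Psi$ by at least $\eps/16$, provided that $\Pi(p)\le3K$.
\end{lemma}

\begin{proof}
Extend $\Psi$ to a convex function on $\R^{2n}$ by interpolating each term of $\Pi$ linearly between integer values of $y_i-x_i$. Let $u=p^*-p$, and consider the $2K$ points $p+\one_{\{u\ge j\}}$ and $p-\one_{\{u\le-j\}}$ for $j\in[K]$. They belong to $\mathcal B$, and their average is $p+u/(2K)$. If two coordinates $a,b$ satisfy $u_a\ge u_b$, then their difference at each of these points is $p_a-p_b$ or $p_a-p_b+1$. Hence $\Pi$ is affine on the convex hull of the points. For fixed $G$ and $s$, the corresponding vectors $z^{G,s}$ have a common ordering, obtained by sorting at $p$ and breaking ties by $u$. So $\Psi$ is affine on the convex hull as well. By convexity, one of the $2K$ points has value at most
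\[\Psi\bigl(p+u/(2K)\bigr)\le\Psi(p)-\frac{\Psi(p)-\Psi(p^*)}{2K}\le\Psi(p)-\frac\eps4.\]

Write $p=(x,y)$ and write this point as $(x\pm\one_{Z_1},y\pm\one_{Z_2})$, with the same sign twice. For that sign, let $\sigma(A,B)=\Psi(x\pm\one_A,y\pm\one_B)-\Psi(x,y)$ for all $A,B\subseteq V$. This is a submodular function on $2n$ elements, by Fact~\ref{Fact:basic}(3) and the convexity of the exponential. Therefore $I(A,B)=\sigma(A,\varnothing)+\sigma(\varnothing,B)-\sigma(A,B)$ is non-decreasing in both arguments. Adding $\one_V$ to both $x$ and $y$ changes $\Psi$ by the constant $F(V)$, so
\[I(Z_1,Z_2)\le I(V,V)=\Psi(x,y+\one_V)+\Psi(x,y-\one_V)-2\Psi(x,y).\]
Let $\psi(s)=\E f(z^{G,s})$, which is $3$-Lipschitz in $s$. The sum over $s$ telescopes, and the right-hand side equals
\[\frac{\psi(0)-\psi(1)+\psi(k+1)-\psi(k)}k+\bigl(e^{1/k}+e^{-1/k}-2\bigr)\Pi(p)\le\frac6k+\frac{6K}{k^2}\le\frac\eps8.\]
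Thus $\sigma(Z_1,\varnothing)+\sigma(\varnothing,Z_2)\le-\eps/4+\eps/8$, and one of these two moves is as claimed.
\end{proof}

\begin{theorem}
\label{Thm:frame}
Algorithm~\ref{Algo:search} makes $\poly(L)$ classical queries and $\poly(L)$ calls to $\block$, with $k=L^2$ and $\eta=\eps/(64K)$. With probability at least $0.9$, its output satisfies $F(\bar S)\le\min_SF(S)+\eps$.
\end{theorem}

\begin{proof}
Initially $\Psi\le K$ by~\eqref{Eq:comparator}. Each move performed decreases $\Psi$ by at least $\eps/64$, and $\Psi\ge\Pi-K$ by~\eqref{Eq:levels}. So there are $O(K/\eps)$ moves, and $\Pi\le2K$ throughout. In particular $y_i<x_i$ for all $i$, that is, $Y_\ell\subseteq X_{\ell+1}$ for all $\ell$.

We now implement line 2. A move $(x+\one_Z,y)$ replaces each $X_\ell$, for $\ell\in[K]$, by a set between $X_\ell$ and $X_{\ell-1}$. A move $(x-\one_Z,y)$ replaces it by a set between $X_{\ell+1}$ and $X_\ell$. In both cases the choices for different $\ell$ are independent, and $\Pi$ changes by a linear function of $\one_Z$ whose coefficients have $\ell_1$-norm at most $2\Pi/k\le k$. Since $Y_{\ell+s}\subseteq X_{\ell+1}$, formula~\eqref{Eq:levels} splits the problem into $K$ instances of Assumption~\ref{Assp:block}. Similarly, a move of $y$ changes the sets $Y_j$ with $k<j\le K$ independently, and $Y_j$ appears in~\eqref{Eq:levels} through $\frac1k\sum_s\wF(Y_j,X_{j-s})$. Since $Y_{j-1}\subseteq X_{j-s}$, these are instances of the complemented form.

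If some move decreases $\Psi$ by $\eps/16$, then line 2 finds one that decreases it by $3\eps/64$, and the loop continues. Hence, by Lemma~\ref{Lem:move} and~\eqref{Eq:comparator}, the final point satisfies $\Psi\le K(\min_SF(S)+3\eps/4)$. By~\eqref{Eq:levels} and Markov's inequality, each set sampled at line 5 is within $\eps$ of the minimum with probability at least $1/4$.
\end{proof}

%=====================================================================
\section{Sublinear Approximate Submodular Minimization}
\label{Sec:algo}

We construct $\block$ in two steps. Section~\ref{Sec:flat} turns $\sieve$ into a subgradient oracle for polymatroid functions. Section~\ref{Sec:block} makes the objective of Assumption~\ref{Assp:block} monotone and runs subgradient descent on it.

\subsection{Flat Subgradients}
\label{Sec:flat}

A subgradient for a chain of sets is a vector $y$ with $y(S)\le h(S)$ for all $S$, and with equality on the chain. The usual greedy subgradient may be supported on a single coordinate. We construct an approximate one whose entries obey prescribed bounds, at the price of rejecting a small set $R$ of elements.

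\begin{proposition}
\label{Prop:flat}
Let $h$ be a polymatroid function, $X_1\subseteq\dots\subseteq X_r$ a chain and $0<\delta\le1/2$. Let $\mu_i=n_i/N$, where the $n_i$ are positive integers with sum $N$. Using $r\sqrt N\cdot\poly(\log N,1/\delta)$ queries, one can compute a random vector $y$ and a random set $R$ such that
\begin{enumerate}
\item $0\le y_i\le\mu_i/\delta$ for all $i$, and $y_i=\mu_i/\delta$ for $i\in R$,
\item $\E y(S)\le h(S)+\delta$ for every fixed set $S$,
\item $\E h(X_\ell\sm R)\le\E y(X_\ell)+5\delta$ for every $\ell\in[r]$.
\end{enumerate}
\end{proposition}

It suffices to treat the case of $N$ elements with all $n_i=1$. In general, replace each $i$ by $n_i$ copies, and give a set of copies the value under $h$ of the elements that it represents. Then let $y_i$ be the sum over the copies of $i$, and put $i$ in $R$ if all its copies are rejected.

The algorithm grows a set $A$. In each round, an element of marginal value $a_i>c$ joins $A$ with probability about $c/a_i$. Its expected contribution to $h(A)$ is then about $c$, whatever $a_i$ may be. We can therefore credit it with $c$ without learning $a_i$. With $c_2$ a sufficiently large constant, the parameters are
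\[T=\lceil c_2\delta^{-4}\ln^2(2N/\delta)\rceil,\qquad c=\frac1{\delta NT},\qquad\theta_j=c(1+\delta)^j,\qquad J=\min\{j:\theta_j\ge1\}.\]

\begin{algorithm}[H]
\caption{Flat subgradient.}
\label{Algo:flat}
\textbf{Input:} a polymatroid function $h$ on $N$ elements, a chain $\varnothing=X_0\subseteq X_1\subseteq\dots\subseteq X_r$, a real $\delta$.\\
\textbf{Output:} a vector $y$ and a set $R$.
\begin{algorithmic}[1]
\State Set $A=\varnothing$ and $y=0$.
\For{$\ell=1,\dots,r$}
\For{$T$ rounds}
\State Let $U_0=X_\ell\sm(X_{\ell-1}\cup A)$.
\State For each $i\in U_0$, draw $j_i\in[J]$ independently, with $\Pr[j_i\ge j]=c/\theta_{j-1}$.
\State For $j\in[J]$, let $U_j=\{i\in U_0:j_i=j\}$.
\State For $0\le j\le J$, compute $Q_j=\sieve(h(\cdot\mid A),U_j,\theta_j,1/T)$.
\State Add $c$ to $y_i$ for all $i\in U_0\sm Q_0$, and add $Q_0\cup\dots\cup Q_J$ to $A$.
\EndFor
\EndFor
\State Output $y$ and $R=X_r\sm A$.
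\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{Prop:flat}]
The query bound follows from Proposition~\ref{Prop:sieve}. An element is credited in at most $T$ rounds, and in exactly $T$ rounds if it ends in $R$. This gives property 1.

Fix a round and condition on the past. Let $A'$ be the value of $A$ after the round, and let $a_i=h(i\mid A)$ for $i\in U_0$. The set $W=\{i\in U_0:a_i\le\theta_{j_i}\}$ is contained in $A'$. Its elements are chosen independently, and the law of $j_i$ gives
\begin{equation}
\label{Eq:prob}
\Pr[i\in W]\ge c/a_i\quad\text{if }a_i>c,\qquad\qquad a_i\Pr[a_i\le\theta_{j_i+1}]\le(1+\delta)^2c\quad\text{for all }i\in U_0.
\end{equation}
The interaction between the elements of $W$ is measured by
\[D=\sum_{i\in U_0:\,a_i>c}\E\Bigl[1-\frac{h(i\mid A\cup W)}{a_i}\Bigr].\]
Consider the potential $\sum_{i\in U_0}\ln(1+a_i/c)$. During the round, the term of $i$ either disappears, or $a_i$ is replaced by a number at most $h(i\mid A\cup W)$. No term increases, and a term with $a_i>c$ drops by at least $(a_i-h(i\mid A\cup W))/(2a_i)$. So the expected drop is at least $D/2$. Summing over all the rounds of the algorithm,
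\begin{equation}
\label{Eq:sumD}
\sum\E D\le2N\ln(1+1/c).
\end{equation}

\emph{Property 2.} By submodularity, Fact~\ref{Fact:basic}(1) and~\eqref{Eq:prob},
\[\E[h(S\cap A')-h(S\cap A)]\ge\E h(S\cap W\mid A)\ge\E\sum_{i\in S\cap W}h(i\mid A\cup W)\ge c\,|\{i\in S\cap U_0:a_i>c\}|-cD.\]
Only elements with $a_i>c$ are credited, since $Q_0$ contains all the others. Summing over the rounds gives $\E y(S)\le h(S)+2cN\ln(1+1/c)\le h(S)+\delta$.

\emph{Property 3.} The sieve may let in some elements of large marginal value. For $1\le j<J$, let $Q'_j=\{i\in Q_j:a_i>\theta_{j+1}\}$. There are no such elements for $j=J$, because $a_i\le1$. Since $\Pr[j_i=j]=\delta c/\theta_j$, Proposition~\ref{Prop:sieve} gives
\begin{equation}
\label{Eq:upper}
\E h(Q'_j\mid A)\le\theta_j\E|Q'_j|+\delta c|U_0|/T.
\end{equation}
For a bound in the other direction, form $W'$ by keeping each $i\in U_j$ that has $a_i>\theta_{j+1}$ with probability $\theta_{j+1}/a_i$, using fresh randomness. Overall, these elements lie in $W'$ independently, with probabilities $\delta(1+\delta)c/a_i\le c/a_i$. So $W'$ is stochastically dominated by $W$. Moreover,
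\[h(Q'_j\mid A)\ge\sum_{i\in Q'_j\cap W'}h(i\mid A\cup W')\ge\sum_{i\in Q'_j\cap W'}a_i-\sum_{i\in W'}\bigl(a_i-h(i\mid A\cup W')\bigr).\]
Taking expectations, $\E h(Q'_j\mid A)\ge\theta_{j+1}\E|Q'_j|-cD$. We subtract this from $1+\delta$ times~\eqref{Eq:upper}, and obtain
\[\E h(Q'_j\mid A)\le cD/\delta+2c|U_0|/T.\]
Every element of $A'\sm A$ lies in $Q_0$, or lies in some $Q'_j$, or satisfies $a_i\le\theta_{j_i+1}$. Also $h(Q_0\mid A)\le c|Q_0|+c|U_0|/T$. By subadditivity and~\eqref{Eq:prob},
\[\E[h(A')-h(A)]\le(1+\delta)^2c\,\E|U_0\sm Q_0|+4c\,\E|Q_0|+3Jc|U_0|/T+JcD/\delta.\]
We sum over the rounds of the first $\ell$ iterations of the outer loop, at the end of which $A=X_\ell\sm R$. The first term sums to $(1+\delta)^2\E y(X_\ell)$. Both $\sum|Q_0|$ and $\sum|U_0|/T$ are at most $N$, and $J=O(\ln(1/c)/\delta)$. So by~\eqref{Eq:sumD} the other terms sum to $O(cN\ln^2(1/c)/\delta^2)$, which is at most $\delta$ for $c_2$ large enough. Property 3 follows, since $\E y(X_\ell)\le3/2$ by property 2.
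\end{proof}

\subsection{Quantum Block Minimization}
\label{Sec:block}

The next lemma is the reason for keeping only a random half of the elements in $\wF$. The negative marginal values that remain are covered by one vector of small norm.

\begin{lemma}
\label{Lem:offset}
Let $F:2^V\to[-1,1]$ be submodular, let $B\subseteq C'$, and let $r\ge1$ be an integer. Using $\poly(r,\log n)$ queries, one can compute with high probability a vector $b\ge0$ with $\|b\|_1=O(r)$ such that
\[\Pr_G\bigl[F(i\mid B\cup(C'\cap G))\ge-b_i\text{ for all }i\in C'\sm B\bigr]\ge1-n2^{-r}.\]
\end{lemma}

\begin{proof}
Let $P=C'\sm B$, $q=1-1/(2r)$ and $\Delta_i=F(i\mid B\cup P_q)$. By Fact~\ref{Fact:basic}(1), we always have $\sum_{i\in P_q}\Delta_i^+\le2$ and $\sum_{i\in P\sm P_q}\Delta_i^-\le2$. Since $\Delta_i$ is independent of the event $i\in P_q$, it follows that $\sum_{i\in P}\E|\Delta_i|\le2/q+2/(1-q)\le8r$.

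Run marginal tests for $F(B\cup\cdot)$ on $\ket P$ to estimate $e_i(\tau)=\E[1-e^{-|\Delta_i|/\tau}]$ within $1/16$, for all $i\in P$ and all $\tau\le32$ in $\{1/n,2/n,4/n,\dots\}$. Let $b_i$ be the least $\tau$ whose estimate is at most $3/16$. It exists because $e_i(\tau)\le1/8$ for $\tau\ge16$. If $b_i>1/n$ then $e_i(b_i/2)\ge1/8$, and so $b_i\le16\,\E|\Delta_i|$. Setting $b_i=0$ outside $P$, we get $\|b\|_1=O(r)$.

Finally, $e_i(b_i)\le1/4$ implies $\Pr[\Delta_i<-b_i]\le1/2$. As $q^r\ge1/2$, we can couple $P\cap G$ to lie in each of $r$ independent copies of $P_q$. The inequality for $i$ then fails only if $\Delta_i<-b_i$ in all the copies, which has probability at most $2^{-r}$.
\end{proof}

\begin{proposition}
\label{Prop:block}
There is a quantum procedure that satisfies Assumption~\ref{Assp:block} and makes $\sqrt n\cdot\poly(\log n,k,1/\eta)$ queries.
\end{proposition}

\begin{proof}
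Apply Lemma~\ref{Lem:offset} to each $B_s$, and let $b$ be the sum of the $k$ vectors. Let $U=C'\sm C$ and $M=2+\|b\|_1+\|v\|_1$. For $\omega=(s,G)$ with $s\in[k]$ uniform, and for $Z\subseteq U$, define
\[h_\omega(Z)=\frac{F\bigl(Z\cap G\mid B_s\cup(C\cap G)\bigr)+b(Z)+v^+(Z)}M,\qquad w=\frac{b+v^-}M.\]
Up to an additive constant, the objective at $X=C\cup Z$ equals $M\varphi(Z)$, where $\varphi(Z)=\E h_\omega(Z)-w(Z)$. Let $Z^*$ be a minimizer of $\varphi$.

Except with probability $n2^{-r}$ over $\omega$, the function $h_\omega$ is a polymatroid function. We will draw $\poly(\log n,k,r,1/\eta)$ samples of $\omega$. So for $r$ a large enough multiple of $\log(2nk/\eta)$, with high probability none of them is exceptional. In the analysis we replace each exceptional $h_\omega$ by $0$. This changes the expectations below by $O(n2^{-r})$, which we absorb in the $O(\cdot)$ terms.

\emph{Subgradient descent.} Let $1/\delta\ge2$ be an integer to be fixed later. Take $n_i=\lfloor nw_i\rfloor+1$ for $i\in U$, so that $N\le2n$ and $w_i\le2\mu_i$. Start from $x^0=0\in[0,1]^U$. At each step $0\le t<\delta^{-4}$, draw a fresh $\omega$. Apply Proposition~\ref{Prop:flat} to $h_\omega$ and to the chain of sets $X_{t,\ell}=\{i:x^t_i\ge\ell\delta\}$, for $\ell\in[1/\delta]$. With its output $(y,R)$, let $g^t=y-w$, and let $x_i^{t+1}$ be the point of $[0,1]$ closest to $x_i^t-\delta^3g^t_i/\mu_i$.

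Write $z=\one_{Z^*}$. Since $|g^t_i|\le\mu_i/\delta$ and $\sum_i\mu_i=1$,
\[\sum_i\mu_i(x_i^{t+1}-z_i)^2\le\sum_i\mu_i(x_i^t-z_i)^2-2\delta^3\langle g^t,x^t-z\rangle+\delta^4.\]
Hence the average of $\langle g^t,x^t-z\rangle$ over $t$ is at most $\delta$. The average of $g^t(X_{t,\ell})$ over $\ell$ differs from $\langle g^t,x^t\rangle$ by at most $\delta\|g^t\|_1$, and $\E\|g^t\|_1\le3$. Properties 2 and 3 of Proposition~\ref{Prop:flat} now give
\begin{equation}
\label{Eq:regret}
\operatorname*{avg}_{t,\ell}\ \E\bigl[h_\omega(X_{t,\ell}\sm R)-w(X_{t,\ell})\bigr]\le\varphi(Z^*)+O(\delta),
\end{equation}
where $\omega$ and $R$ are those of step $t$.

\emph{Rounding.} The set $R$ depends on $\omega$, and we have to replace it by a set that does not. Let $\kappa=\sqrt\delta$ and condition on $x^t$. Repeating step $t$ independently $\so(1/\kappa^2)$ times, we find with high probability a set $R_t$ such that
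\[\{i:\Pr[i\in R]\ge2\kappa\}\subseteq R_t\subseteq\{i:\Pr[i\in R]\ge\kappa\}.\]
Our candidates are the sets $Z_{t,\ell}=X_{t,\ell}\sm R_t$. By property 1 we have $w(R)\le2\mu(R)\le2\delta\,y(U)$, and therefore $w(R_t)\le\E w(R)/\kappa\le3\kappa$. Each $i\in Z_{t,\ell}$ lies in $R$ with probability at most $2\kappa$. Conditioned on the value of $s$ and on $i\in G$, this probability is at most $4k\kappa$. For each $s$, apply Lemma~\ref{Lem:delete} to $F(B_s\cup\cdot)$ on $P=(C\cup Z_{t,\ell})\sm B_s$, with deleted set $R\cap Z_{t,\ell}$. Adding the linear terms of $h_\omega$, we get
\[\E h_\omega(Z_{t,\ell})\le\E h_\omega(Z_{t,\ell}\sm R)+O(\sqrt{k\kappa})\le\E h_\omega(X_{t,\ell}\sm R)+O(\sqrt{k\kappa}).\]
Together with~\eqref{Eq:regret}, this shows that the average of $\varphi(Z_{t,\ell})-\varphi(Z^*)$ has expectation $O(\sqrt k\,\delta^{1/4})$.

Choose $1/\delta=\poly(k,M,1/\eta)$ so that this is at most $\eta/(4M)$. By Markov's inequality, with probability at least $1/2$ some candidate is within $\eta/(2M)$ of the minimum of $\varphi$. We repeat the descent a logarithmic number of times, estimate $\varphi$ on every candidate within $\eta/(4M)$ by classical sampling, and output $C\cup Z$ for the best candidate $Z$. The query bound follows from Proposition~\ref{Prop:flat}, since $N\le2n$ and $M=O(kr)$.
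\end{proof}

\subsection{Quantum Approximate Submodular Minimization}

\begin{theorem}
\label{Thm:main}
Given a submodular function $F:2^V\to[-1,1]$ and $0<\eps<1$, a quantum algorithm can find, with probability at least $2/3$, a set $\bar S$ with $F(\bar S)\le\min_S F(S)+\eps$ using $\sqrt n\cdot\poly(\log n,1/\eps)$ queries.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{Algo:search} with the procedure of Proposition~\ref{Prop:block}. Each function given to a marginal test can be evaluated with $O(1)$ queries to $F$. By Theorem~\ref{Thm:frame}, the number of calls to $\block$ and the parameters $k$ and $1/\eta$ are all $\poly(\log n,1/\eps)$. So the expected number of queries is at most $\sqrt n\cdot\poly(\log n,1/\eps)$. Stopping at ten times this bound lowers the success probability by at most $0.1$.
\end{proof}

Apart from the queries, the algorithm only performs single-qubit rotations, measurements, reversible arithmetic and classical sampling. It therefore runs in polynomial time.

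%=====================================================================
\section{Lower Bounds}
\label{Sec:lower}

We may assume that $n=2m$ and $V=[m]\times\{0,1\}$. For $z\in\{0,1\}^m$, let $S_z=\{(j,z_j):j\in[m]\}$. Both proofs use a family of submodular functions $F_z$ with minimizer $S_z$, and the following form of the adversary method~\cite{Amb02,HNS02}.

\begin{lemma}
\label{Lem:adv}
Let $\Gamma$ be a symmetric stochastic matrix indexed by $\{0,1\}^m$. Let $\Gamma_X$ be obtained from it by setting to $0$ the entries with $F_z(X)=F_{z'}(X)$, and suppose that $\|\Gamma_X\|\le\beta$ for all $X$. Then the states $\psi_z$ of a quantum algorithm after $Q$ queries satisfy
\[2^{-m}\sum_{z,z'}\Gamma(z,z')\,|\langle\psi_z|\psi_{z'}\rangle|\ge1-2\beta Q.\]
\end{lemma}

\begin{proof}
The left-hand side is initially $1$. Let $a_X(z)$ be the norm of the component of $\psi_z$ that queries $X$. One query changes the left-hand side by at most $2^{1-m}\sum_Xa_X^{\top}\Gamma_Xa_X\le2\beta$.
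\end{proof}

\begin{theorem}
\label{Thm:lbApprox}
For every constant $\eps<1/2$, minimizing a submodular function with range $[-1,1]$ up to $\eps$, with probability $2/3$, requires $\Omega(\sqrt n)$ quantum queries and $\Omega(n)$ randomized queries.
\end{theorem}

\begin{proof}
Let $F_z(X)=1_{X\not\subseteq S_z}-|X|/n$. This is a submodular function with minimum $-1/2$, and a query to it is a wildcard query~\cite{AM14}. A solution is a subset of $S_z$ of size at least $(1-2\eps)m$, and it can be checked with one more query. Read off the bits that a solution reveals, and guess all the other bits at random. For uniform $z$ and $j$, this predicts $z_j$ with probability at least $1/2+\alpha$, where $\alpha=(1-2\eps)/3$.

By Fano's inequality, the predictions carry $\Omega(\alpha^2m)$ bits of information about $z$. A classical query reveals at most one bit, which gives the randomized bound.

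For the quantum bound, let $\Gamma$ be the adjacency matrix of the hypercube divided by $m$. The set $\{z:X\subseteq S_z\}$ is a subcube or is empty. The edges that leave it form disjoint stars with at most $m$ leaves, so $\|\Gamma_X\|\le1/\sqrt m$. The final states of neighboring inputs have average trace distance at least $2\alpha$, hence average overlap at most $\sqrt{1-4\alpha^2}\le1-2\alpha^2$. Lemma~\ref{Lem:adv} gives $Q\ge\alpha^2\sqrt m$.
\end{proof}

The values of this $F_z$ on the prefixes of a permutation are determined by the length of the longest prefix contained in $S_z$, which has $O(\log n)$ bits. So $\Omega(n/\log n)$ queries are needed if each query is restricted to the prefixes of a classically stored permutation, as claimed in Section~\ref{Sec:prelim}.

\begin{theorem}
\label{Thm:lbExact}
Finding an exact minimizer of a submodular function, with probability $2/3$, requires $\Omega(n)$ quantum queries.
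\end{theorem}

\begin{proof}
We use the layered functions of~\cite{CGJS22}, with layers of size two. Let $E_{m+1}=0$. For $X\subseteq\{j,\dots,m\}\times\{0,1\}$, let $X'$ be the part of $X$ in the layers after $j$, and define
\[E_j(X)=\begin{cases}
E_{j+1}(X')/(4n)&\text{if $X$ contains $(j,z_j)$ but not $(j,1-z_j)$,}\\
1+|X'|/(2n)&\text{if $X$ contains neither,}\\
1-|X'|/(2n)&\text{if $X$ contains both,}\\
2&\text{otherwise.}
\end{cases}\]
These functions have range $[0,2]$. We check submodularity by induction, on pairs of elements. For the two elements of layer $j$, it reads $E_{j+1}(X')/(4n)+2\ge2$. For two later elements, it is the induction hypothesis. For a mixed pair, note that the marginal value of a later element is $1/(2n)$, lies in $[-1/(2n),1/(2n)]$, or is $-1/(2n)$, according to whether $X$ has zero, one or two elements in layer $j$. Thus $F_z=E_1$ is submodular, and $S_z$ is its only zero.

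Fix $X$, and choose $u\in\{0,1\}^m$ such that $(j,u_j)\in X$ whenever $X$ has exactly one element in layer $j$. The value $F_z(X)$ depends on $z$ only through the first layer in which $X$ and $S_z$ differ. It is therefore a function of the length of the longest common prefix of $z$ and $u$. Let $C_a$ be the set of strings $z$ for which this length is $a$, so that $|C_a|\le2^{m-a}$.

Let $\Gamma(z,z')=2^{-(m-j)}/m$ if $z$ and $z'$ first differ at position $j$, and $\Gamma(z,z)=0$. This matrix is symmetric and stochastic. The blocks $C_a\times C_a$ of $\Gamma_X$ vanish. For $a<b$, the entries of the block $C_a\times C_b$ are at most $2^{-(m-a-1)}/m$, so that block has norm at most $2^{1-(b-a)/2}/m$. Summing over $b-a$ gives $\|\Gamma_X\|\le10/m$. A correct algorithm identifies $z$, so the final states of distinct inputs have overlap at most $2\sqrt2/3$. Lemma~\ref{Lem:adv} gives $Q=\Omega(m)$.
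\end{proof}

%=====================================================================
\end{document}
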